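\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}[1]{\mathcal{#1}}
\DeclareMathOperator{\df}{def}

\title{Beyond Wagon's bound via the $(p,q)$-theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1980, Wagon proved that a graph with clique number $\omega$ and no induced matching of size $t$ has chromatic number $O(\omega^{2t-2})$. Gy\'arf\'as asked in 1987 for the true order of magnitude when $t=2$. We show that Wagon's bound is not of the right order for any $t\ge 2$: for large $\omega$, the chromatic number is at most $(2\omega^2/\log\log\omega)^{t-1}$. In particular, $2K_2$-free graphs satisfy $\chi=o(\omega^2)$.

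The proof views coloring as a piercing problem in the convexity space of maximal independent sets, following Liu, Shangguan, Skokan and Xu. Its main ingredient is a $(p,q)$-type theorem with polynomial bounds for systems of convex sets. This gives a power saving over Wagon's bound on the vertices that have few non-neighbors in a maximum clique.
\end{abstract}

\section{Introduction}
\subsection{Overview}
A class of graphs is \emph{$\chi$-bounded} if the chromatic number of its members is bounded by a function of their clique number; see the survey~\cite{SS}. One of the earliest results in this area concerns induced matchings. A graph is \emph{$tK_2$-free} if it has no induced matching with $t$ edges. Let $f_t(\omega)$ be the largest chromatic number of a $tK_2$-free graph with clique number at most $\omega$. In 1980, Wagon~\cite{Wagon} proved that
\[
 f_2(\omega)\le\binom{\omega+1}{2}\qquad\text{and}\qquad f_t(\omega)=O(\omega^{2t-2}).
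\]
His argument spends one color, or one recursive call, on each edge of a maximum clique. In his 1987 collection of problems, Gy\'arf\'as~\cite{Gyarfas} asked for the order of magnitude of $f_2$. Much work on $2K_2$-free graphs has followed. For instance, Gaspers and Huang~\cite{GH} determined that $f_2(3)=4$, and Gei{\ss}er~\cite{Geisser} improved Wagon's bound by a linear term. To our knowledge, however, no bound of smaller order than Wagon's has been proved for any $t\ge2$.

The problem is closely tied to Ramsey theory. If $H$ has no $C_4$ as a subgraph, then its complement is $2K_2$-free and has chromatic number at least $|V(H)|/3$. Hence
\begin{equation}\label{eq:ramsey}
 R(C_4,K_{\omega+1})\le 3f_2(\omega)+1 .
\end{equation}
The Ramsey number $R(C_4,K_\omega)$ is $\Omega(\omega^{3/2}/\log\omega)$ by Bohman and Keevash~\cite{BK}. It is $O(\omega^2/\log^2\omega)$ by an argument of Szemer\'edi, see~\cite{CLRZ}, and Erd\H{o}s conjectured that it is $O(\omega^{2-c})$ for some $c>0$, see~\cite{CG}. The logarithmic saving for the Ramsey number does not transfer directly to $f_2$. Coloring a graph by repeatedly removing large independent sets loses a factor logarithmic in its number of vertices, and that number is not bounded in terms of $\omega$.

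Our main result shows that Wagon's bound never gives the right order of magnitude.

\begin{theorem}\label{thm:main}
For every $t\ge2$ there is $\omega_0$ such that for all $\omega\ge\omega_0$,
\[
 f_t(\omega)\le\left(\frac{2\omega^2}{\log\log\omega}\right)^{t-1}.
\]
In particular, $f_2(\omega)=o(\omega^2)$.
\end{theorem}

Theorem~\ref{thm:main} settles whether the answer to Gy\'arf\'as's question is quadratic. It does not determine the order of $f_2$, which remains open. By~\eqref{eq:ramsey}, a power saving would prove Erd\H{o}s's conjecture.

\subsection{Wagon's bound meets the $(p,q)$-theorem}
Liu, Shangguan, Skokan and Xu~\cite{LSSX} studied chromatic thresholds by associating with a graph a convexity space whose points are the maximal independent sets. Coloring then becomes piercing, and the absence of large induced matchings becomes a fractional Helly theorem. This makes available the method of Alon and Kleitman~\cite{AK} for the $(p,q)$-theorem. Induced matchings were also used to pierce maximum independent sets in~\cite{ALXZ}, and Holmsen~\cite{HolmsenSurvey} used the same kind of space to obtain $\chi$-bounded classes of hypergraphs.

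Applied to the whole graph, this method gives weaker bounds than Wagon's. We instead apply it to many small parts of the graph at once, at a scale where polynomial losses are affordable. The objects we pierce are not single vertices. They are the cliques that obstruct a Hall-type condition.

Call a set of vertices of $G$ a \emph{cell} if it is independent, or if there is an edge $uv$ such that the set contains neither $u$, nor $v$, nor any of their neighbors. If $G$ is $tK_2$-free with $t\ge2$, then every cell induces a $(t-1)K_2$-free graph. Wagon's argument covers $V(G)$ by $\binom{\omega+1}{2}$ cells. Vertices with many non-neighbors in a maximum clique are easy to cover more economically. For the other vertices we obtain a power saving.

\begin{theorem}\label{thm:power}
Let $t\ge2$, $r\ge1$ and $C=(4t+10)2^t+2$. Let $G$ be a $tK_2$-free graph with clique number at most $\omega$, and let $K$ be a maximum clique of $G$. Then the vertices outside $K$ that have at most $r$ non-neighbors in $K$ can be covered by at most
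\[
 200\,t^2\,16^r\,\omega^{\,2-\frac{1}{3^rC}}
\]
cells.
\end{theorem}

\subsection{Applications}
Theorem~\ref{thm:main} can be read as a quantitative $(p,2)$-theorem. A family of sets has the \emph{$(p,2)$-property} if among any $p$ members some two intersect. It has \emph{Helly number at most $2$} if every pairwise intersecting subfamily has a common point. It has \emph{colorful Helly number at most $t$} if the following holds for any $t$ subfamilies: if every choice of one member from each has a common point, then one of the subfamilies has a common point.

\begin{cor}\label{cor:pq}
Let $t\ge2$ and let $p$ be sufficiently large in terms of $t$. Let $\C F$ be a finite family of nonempty sets with Helly number at most $2$ and colorful Helly number at most $t$. If $\C F$ has the $(p,2)$-property, then it can be pierced by $(2p^2/\log\log p)^{t-1}$ points.
\end{cor}

For the fractional chromatic number $\chi_f$, our tools combine with the classical argument for $R(C_4,K_\omega)$ to give the same saving as is known for that Ramsey number.

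\begin{theorem}\label{thm:frac}
Every $2K_2$-free graph $G$ with clique number $\omega\ge2$ satisfies $\chi_f(G)=O(\omega^2/\log^2\omega)$.
\end{theorem}

\medskip
{\bf\noindent Notations.} Graphs are finite and simple, and logarithms are natural. We write $N(v)$ for the neighborhood of $v$ and $N[v]=N(v)\cup\{v\}$. For a set $J$, we write $N(J)$ and $N[J]$ for the corresponding unions over $v\in J$. The empty set counts as a clique and as an independent set. A tuple of vertices is \emph{complete} if any two of its entries are equal or adjacent. If $\mu$ is a measure on vertices, we measure tuples by the product measure.

\medskip
{\bf\noindent Structure of this paper.} In Section~\ref{sec:framework} we set up the geometric framework, deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:pq} from Theorem~\ref{thm:power}, and prove the $(p,q)$-type theorem. Section~\ref{sec:power} proves Theorem~\ref{thm:power}, and Section~\ref{sec:frac} proves Theorem~\ref{thm:frac}. We close with some remarks in Section~\ref{sec:remarks}.

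\section{A geometric framework}\label{sec:framework}
We recall the dictionary between graphs and convex sets in Section~\ref{sec:dict}. In Section~\ref{sec:main} we state the main lemmas and prove Theorem~\ref{thm:main}. The geometric lemmas are proved in Sections~\ref{sec:helly} and~\ref{sec:systems}.

\subsection{The convexity space of a graph}\label{sec:dict}
For a vertex $v$ of a graph $G$, let $F_v$ be the set of maximal independent sets of $G$ that contain $v$. The family $\C B(G)=\{F_v:v\in V(G)\}$ generates the convexity space studied in~\cite{LSSX}; the construction is also implicit in~\cite{AKMM}. The sets $F_u$ and $F_v$ are disjoint exactly when $uv\in E(G)$. Thus the intersection graph of $\C B(G)$ is the complement $H$ of $G$. Table~\ref{tab} summarizes the correspondence.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
\toprule
\textbf{The graph $G$} & \textbf{Its complement $H$} & \textbf{The family $\C B(G)$}\\
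\midrule
independent set & clique & sets with a common point\\
clique & independent set & pairwise disjoint sets\\
chromatic number & clique cover number & piercing number\\
$tK_2$-free & no induced $K_{2,\dots,2}$ with $t$ parts & colorful Helly number $\le t$\\
\bottomrule
\end{tabular}
\caption{Three descriptions of the same object}\label{tab}
\end{table}

It is convenient to work in $H$. Throughout Sections~\ref{sec:framework} and~\ref{sec:power} we fix $t\ge2$, a positive integer $\omega$, a $tK_2$-free graph $G$ with clique number at most $\omega$, and a maximum clique $K$ of $G$. We also set $C=(4t+10)2^t+2$. \emph{From now on, adjacency, neighborhoods, cliques and independent sets refer to $H$, unless $G$ is named.}

In these terms, $K$ is a maximum independent set and $|K|\le\omega$. A cell is a clique, or a subset of $N(u)\cap N(v)$ for distinct non-adjacent vertices $u,v$. For $X\subseteq V(H)$, let $\kappa(X)$ be the least number of cells that cover $X$. The function $\kappa$ is monotone and subadditive. The following lemma is Wagon's argument.

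\begin{lemma}[\cite{Wagon}]\label{lem:wagon}
If $X$ contains no independent set of size greater than $b$, then $\kappa(X)\le b^2$. Moreover, $\kappa(N(i))\le\omega$ for every $i\in K$.
\end{lemma}
\begin{proof}
Let $I$ be a maximum independent set in $X$. Every vertex of $X\setminus I$ has a neighbor in $I$. Those with at least two lie in the $\binom{|I|}{2}$ cells $N(i)\cap N(j)$, where $i,j\in I$ are distinct. For $i\in I$, consider $i$ together with the vertices of $X$ whose only neighbor in $I$ is $i$. This set is a clique, since two non-adjacent members could replace $i$ and enlarge $I$. Hence $\kappa(X)\le\binom{|I|+1}{2}\le b^2$. When $X=V(H)$ and $I=K$, the set $N(i)$ is covered by one of these cliques and the $|K|-1$ cells $N(i)\cap N(j)$.
\end{proof}

\subsection{Main lemmas and proof of Theorem~\ref{thm:main}}\label{sec:main}
If $J$ is an independent set disjoint from $K$, then $(K\setminus N(J))\cup J$ is independent. So $|J|\le|N(J)\cap K|$. We will work with a relaxed form of this Hall-type condition.

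\begin{defn}
Let $h\ge1$, $B\subseteq K$ and $X\subseteq V(H)\setminus K$. The pair $(X,B)$ is \emph{$h$-expanding} if every independent set $J\subseteq X$ satisfies $|J|\le h\,|N(J)\cap B|$.
\end{defn}

In an expanding pair, every vertex of $X$ has a neighbor in $B$. Our plan is to take these neighbors away one at a time while keeping the pair expanding. Once none is left, $X$ must be empty. The next lemma performs one step, at the price of few cells.

\begin{lemma}\label{lem:step}
Let $h\ge1$ and $0<\gamma\le1$ satisfy $(2h/\gamma)^C\le\omega$. Let $(X,B)$ be $h$-expanding, and let $W\subseteq B$ with $|W|\le\lceil\gamma\omega\rceil$. Then $X\cap N(W)=X_0\cup X_1\cup\dots\cup X_t$, where
\begin{itemize}
\item $\kappa(X_0)\le 50\,t^2h^2\gamma^2\omega^2$, and
\item $(X_\ell,B\setminus W)$ is $4h$-expanding for every $\ell\in[t]$.
\end{itemize}
\end{lemma}

Here is the idea of its proof. Take an independent set $J$ that violates the new condition as much as possible. Then $J$ is small, and the vertices with no neighbor in $J$ essentially satisfy the new condition. Now let $x$ be adjacent to $y\in J$ and to $i\in W$. If $y$ and $i$ are non-adjacent, then $x$ lies in the cell $N(y)\cap N(i)$, and there are few such cells. The difficulty is that $y$ and $i$ may be adjacent. To deal with this, we use $t$ nearly optimal sets $J$ that rarely form a clique inside the same neighborhood $N(i)$. They are supplied by the following $(p,q)$-type theorem.

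Let $S_1,\dots,S_w$ be pairwise disjoint sets of vertices. We say that sets $J^1,\dots,J^t$ are \emph{tied at $i$} if there is a complete tuple $(y^1,\dots,y^t)$ with $y^\ell\in J^\ell\cap S_i$ for all $\ell\in[t]$.

\begin{lemma}[$(p,q)$-theorem for systems]\label{lem:systems}
Let $L\ge2$ and $0<\gamma\le1$. Let $\C J$ be a nonempty family of subsets of $S_1\cup\dots\cup S_w$, each of size at most $Lw$. Suppose that any $t$ members of $\C J$, not necessarily distinct, are tied at more than $\gamma w$ indices. Then there is a set $R$ that meets every member of $\C J$ and satisfies $\kappa(R)\le w(L/\gamma)^{C-2}$.
\end{lemma}

Iterating Lemma~\ref{lem:step} gives Theorem~\ref{thm:power}, as we show in Section~\ref{sec:power}. We first derive its consequences.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega$ be large and put $r=\lfloor\frac13\log\log\omega\rfloor$. Split $K$ into $r$ parts of size at most $\lceil\omega/r\rceil$. A vertex with more than $r$ neighbors in $K$ has two in the same part. So all such vertices are covered by
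\[
 r\binom{\lceil\omega/r\rceil}{2}\le\frac{\omega^2}{2r}+\frac{\omega}{2}
\]
cells. The set $K$ is covered by $\omega$ singletons. As $16^r\le\log\omega$ and $3^r\le\sqrt{\log\omega}$, Theorem~\ref{thm:power} covers the remaining vertices by at most $200t^2\omega^2(\log\omega)\,e^{-\sqrt{\log\omega}/C}$ cells. Altogether,
\[
 \kappa(V(H))\le\Big(\frac32+o(1)\Big)\frac{\omega^2}{\log\log\omega}\le\frac{2\omega^2}{\log\log\omega},
\]
where the $o(1)$ term depends only on $t$ and $\omega$. Every cell induces a $(t-1)K_2$-free subgraph of $G$. Hence $f_t(\omega)\le\frac{2\omega^2}{\log\log\omega}\,f_{t-1}(\omega)$ for all large $\omega$. Since $f_1(\omega)=1$, the theorem follows by induction on $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pq}]
Let $G$ be the graph on $\C F$ in which two sets are adjacent if they are disjoint. Its clique number is less than $p$. Each independent set of $G$ has a common point, so $\C F$ can be pierced by $\chi(G)$ points. An induced matching of size $t$ in $G$ would give $t$ disjoint pairs such that every choice of one set from each pair is pairwise intersecting. Every such choice would then have a common point, contrary to the bound on the colorful Helly number. Thus $G$ is $tK_2$-free, and Theorem~\ref{thm:main} applies.
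\end{proof}

\subsection{Weak nets and fractional Helly}\label{sec:helly}
Lemma~\ref{lem:systems} needs two ingredients, both with polynomial bounds. The first plays the role of a weak $\eps$-net theorem.

\begin{lemma}\label{lem:net}
Let $Q$ be a random clique, let $\beta>0$, and let $X$ be the set of vertices $x$ with $\Pr(x\in Q)\ge\beta$. Then $\kappa(X)\le\beta^{-2}$.
\end{lemma}
\begin{proof}
A clique contains at most one vertex of an independent set. So independent subsets of $X$ have size at most $1/\beta$, and Lemma~\ref{lem:wagon} applies.
\end{proof}

The second is a fractional Helly theorem. It is a weighted form of a theorem of Holmsen~\cite{Holmsen}; the case $t=2$ goes back to Gy\'arf\'as, Hubenko and Solymosi~\cite{GHS}. We include a proof along Holmsen's lines.

\begin{lemma}\label{lem:helly}
Let $\mu$ be a measure on $V(H)$ of total mass at most $1$. If the complete $t$-tuples have measure at least $\alpha>0$, then some clique has measure at least $\big(\frac{\alpha}{128t}\big)^{2^{t-1}}$.
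\end{lemma}
\begin{proof}
Call an ordered pair of distinct non-adjacent vertices a \emph{non-edge}.

\begin{claim}\label{cl:sparse}
Let $Y$ be a set of measure $m>0$. Then $Y$ contains a clique of measure at least $m/2$, or the non-edges in $Y$ have measure at least $m^2/(32t)$.
\end{claim}
\begin{poc}
Suppose that the non-edges in $Y$ have smaller measure. Delete each vertex whose $G$-neighborhood in $Y$ has measure greater than $m/(8t)$. By Markov's inequality this removes measure at most $m/4$. In what remains, take a maximal induced matching of $G$; it has at most $t-1$ edges. Delete all $G$-neighbors of its vertices, which include these vertices themselves. This removes measure at most $m/4$. By maximality no edge of $G$ is left, so the remaining set is a clique of $H$.
\end{poc}

Let $\eta$ be the largest measure of a clique. We construct sets $V(H)=Y_t\supseteq Y_{t-1}\supseteq\cdots$. Let $\alpha_j$ be the measure of the complete $j$-tuples in $Y_j$, so that $\alpha_t\ge\alpha$.

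Suppose that $j\ge1$ and $\alpha_j>4\eta$. For a complete $(j-1)$-tuple $\sigma$ in $Y_j$, let $Y(\sigma)$ be the set of vertices of $Y_j$ that extend $\sigma$ to a complete $j$-tuple, and let $m(\sigma)=\mu(Y(\sigma))$. The empty tuple is given measure $1$. Then $\alpha_j=\sum_\sigma\mu(\sigma)m(\sigma)$, and the terms with $m(\sigma)>2\eta$ contribute at least $\alpha_j/2$. For those $\sigma$, the second alternative of Claim~\ref{cl:sparse} holds for $Y(\sigma)$. By the Cauchy--Schwarz inequality, the triples $(\sigma,u,v)$ in which $(u,v)$ is a non-edge in $Y(\sigma)$ have measure at least $\alpha_j^2/(128t)$.

By averaging, there is a non-edge $(u_j,v_j)$ in $Y_j$ such that the tuples $\sigma$ with $u_j,v_j\in Y(\sigma)$ have measure at least $\alpha_j^2/(128t)$. As $u_j$ and $v_j$ are distinct and non-adjacent, neither is an entry of such a $\sigma$. So these tuples lie in $Y_{j-1}:=Y_j\cap N(u_j)\cap N(v_j)$, and $\alpha_{j-1}\ge\alpha_j^2/(128t)$.

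This step cannot succeed for all of $j=t,\dots,1$, because the pairs $u_jv_j$ would form an induced matching of size $t$ in $G$. Hence the construction reaches some $j\ge1$ with $\alpha_j\le4\eta$. Since $\frac{\alpha_j}{128t}\ge\big(\frac{\alpha}{128t}\big)^{2^{t-j}}$, the lemma follows.
\end{proof}

\subsection{A $(p,q)$-theorem for systems}\label{sec:systems}
We follow the scheme of Alon and Kleitman~\cite{AK}: fractional Helly, then duality, then weak nets. Its use for objects with several components is in the spirit of Alon's argument for $d$-intervals~\cite{Alon}. What matters for us is that the cost per component does not depend on $w$.

\begin{proof}[Proof of Lemma~\ref{lem:systems}]
Put $M=4L/\gamma$ and $\beta=(128tM^{t+1})^{-2^{t-1}}$. A \emph{clique system} is a tuple $(Q_1,\dots,Q_w)$ of cliques with $Q_i\subseteq S_i$.

\begin{claim}\label{cl:heavy}
For every random member $J$ of $\C J$, some clique system satisfies
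\[
 \mathbb E\,|J\cap(Q_1\cup\dots\cup Q_w)|\ge\beta Lw .
\]
\end{claim}
\begin{poc}
Define a measure $\mu_i$ on $S_i$ by $\mu_i(y)=\Pr(y\in J)$. Then $\sum_i\mu_i(S_i)\le Lw$, so at most $\gamma w/4$ indices have $\mu_i(S_i)>M$. Let $p_i$ be the probability that $t$ independent copies of $J$ are tied at $i$. By assumption, $\sum_ip_i>\gamma w$. The indices with $p_i<\gamma/4$ contribute at most $\gamma w/4$ to this sum. Therefore at least $\gamma w/2$ indices satisfy both $\mu_i(S_i)\le M$ and $p_i\ge\gamma/4$.

Fix such an index. By the union bound, the complete $t$-tuples have $\mu_i$-measure at least $p_i$. The measure $\mu_i/M$ has total mass at most $1$, and under it they have measure at least $\gamma/(4M^t)\ge M^{-(t+1)}$. Lemma~\ref{lem:helly} gives a clique $Q_i\subseteq S_i$ with $\mu_i(Q_i)\ge\beta M$. Take $Q_i=\varnothing$ for all other indices. The expectation in the claim equals $\sum_i\mu_i(Q_i)\ge\frac{\gamma w}{2}\beta M\ge\beta Lw$.
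\end{poc}

By Claim~\ref{cl:heavy} and the minimax theorem, there is a random clique system such that $\mathbb E\,|J\cap(Q_1\cup\dots\cup Q_w)|\ge\beta Lw$ for every fixed $J\in\C J$. Let
\[
 R=\bigcup_{i\in[w]}\{y\in S_i:\Pr(y\in Q_i)\ge\beta\}.
\]
Every $J\in\C J$ has at most $Lw$ elements, so it meets $R$. By Lemma~\ref{lem:net}, $\kappa(R)\le w\beta^{-2}$. Finally, write $x=L/\gamma\ge2$. Then $M\le x^3$ and $128t\le x^{t+7}$, so $\beta^{-2}\le x^{(4t+10)2^t}=x^{C-2}$.
\end{proof}

\section{A power saving near a maximum clique}\label{sec:power}

\subsection{Proof of Lemma~\ref{lem:step}}
Let $w=\lceil\gamma\omega\rceil$ and $B'=B\setminus W$. The hypothesis gives $\gamma\omega\ge1$, so $w\le2\gamma\omega$; also $w\le\omega$. We discard vertices of $X\cap N(W)$ in four steps, and the discarded vertices form $X_0$.

\medskip
\noindent\textbf{Step 1: one neighbor in $W$.}
Discard the vertices with at least two neighbors in $W$. This costs at most $w^2$ cells. Let $Y$ be the set of remaining vertices of $X\cap N(W)$, and let $S_i=Y\cap N(i)$ for $i\in W$. These sets partition $Y$, and $\kappa(S_i)\le\omega$ by Lemma~\ref{lem:wagon}. When applying Lemma~\ref{lem:systems}, we add empty sets so that there are exactly $w$ of them.

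Define the \emph{deficiency} of an independent set $J\subseteq Y$ by
\[
 \df(J)=|J|-2h\,|N(J)\cap B'| .
\]
For $Z\subseteq Y$, let $D(Z)\ge0$ be the largest deficiency of an independent subset of $Z$. If $\df(J)\ge0$, then the expansion of $(X,B)$ gives $|J|\le hw+h|N(J)\cap B'|\le hw+|J|/2$. Thus
\begin{equation}\label{eq:small}
 \df(J)\ge0\quad\Longrightarrow\quad|J|\le2hw .
\end{equation}
In particular, $D(Y)\le2hw$.

\medskip
\noindent\textbf{Step 2: nearly optimal sets that are rarely tied.}

\begin{claim}\label{cl:untied}
There are a set $Z\subseteq Y$ with $\kappa(Y\setminus Z)\le\gamma w\omega$ and independent sets $J^1,\dots,J^t\subseteq Z$ such that
\begin{itemize}
\item $\df(J^\ell)\ge\max\{0,D(Z)-\gamma w\}$ for every $\ell\in[t]$, and
\item $J^1,\dots,J^t$ are tied at no more than $\gamma w$ indices.
\end{itemize}
\end{claim}
\begin{poc}
Start with $Z=Y$. Let $\C J$ be the family of independent subsets of $Z$ with deficiency at least $\max\{0,D(Z)-\gamma w\}$. This family is nonempty. If some $t$ of its members, not necessarily distinct, are tied at no more than $\gamma w$ indices, we stop.

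Otherwise $\varnothing\notin\C J$, so $D(Z)>\gamma w$. By~\eqref{eq:small}, Lemma~\ref{lem:systems} applies with $L=2h$. It gives a set $R$ that meets every member of $\C J$ and has $\kappa(R)\le w(2h/\gamma)^{C-2}$. No independent subset of $Z\setminus R$ belongs to $\C J$, so $D(Z\setminus R)<D(Z)-\gamma w$. Replace $Z$ by $Z\setminus R$ and repeat.

Since $D(Y)\le2hw$, there are at most $2h/\gamma$ replacements. Their total cost is at most $w(2h/\gamma)^{C-1}\le\gamma w\omega$.
\end{poc}

Discard $Y\setminus Z$.

\medskip
\noindent\textbf{Step 3: avoiding one of the sets $J^\ell$.}
Let $U=W\cup J^1\cup\dots\cup J^t$. By~\eqref{eq:small}, $|U|\le3thw$. Discard the vertices of $Z$ that belong to $U$ or have two distinct non-adjacent neighbors in $U$. This costs at most $|U|+\binom{|U|}{2}\le9t^2h^2w^2$ cells. Also discard $S_i$ for each index $i$ at which $J^1,\dots,J^t$ are tied. This costs at most $\gamma w\omega$ cells. Let $Z'$ be what remains of $Z$.

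\begin{claim}\label{cl:avoid}
For every $x\in Z'$, there is $\ell\in[t]$ such that $x$ has no neighbor in $J^\ell$.
\end{claim}
\begin{poc}
Let $x\in S_i$, and suppose that $x$ has a neighbor $y^\ell\in J^\ell$ for every $\ell$. As $x$ was not discarded, its neighbors in $U$ form a clique. This clique contains $i$ and all the $y^\ell$. Hence each $y^\ell$ is adjacent to $i$, so it lies in $S_i$, and $(y^1,\dots,y^t)$ is complete. Thus $J^1,\dots,J^t$ are tied at $i$. But then $S_i$ was discarded, a contradiction.
\end{poc}

Let $Z_\ell=Z'\setminus N(J^\ell)$. By Claim~\ref{cl:avoid}, $Z'=Z_1\cup\dots\cup Z_t$.

\medskip
\noindent\textbf{Step 4: restoring expansion.}
Call an independent set $I$ \emph{bad} if $|I|>4h|N(I)\cap B'|$.

\begin{claim}\label{cl:bad}
Every bad set $I\subseteq Z_\ell$ has size less than $2\gamma w$.
\end{claim}
\begin{poc}
The sets $I$ and $J^\ell$ are disjoint, and their union is an independent subset of $Z$. Therefore
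\[
 D(Z)\ge\df(I\cup J^\ell)\ge\df(I)+\df(J^\ell)\ge\df(I)+D(Z)-\gamma w .
\]
So $\df(I)\le\gamma w$. On the other hand, $\df(I)>|I|/2$ because $I$ is bad.
\end{poc}

Let $I_\ell$ be a largest bad subset of $Z_\ell$, or the empty set if there is none. Put $X_\ell=Z_\ell\setminus N[I_\ell]$. A bad subset of $X_\ell$ would form a larger bad subset of $Z_\ell$ together with $I_\ell$. Hence $(X_\ell,B')$ is $4h$-expanding.

It remains to discard $Z_\ell\cap N[I_\ell]$ for each $\ell$. Let $y\in I_\ell$, say $y\in S_i$. Then $y$ is non-adjacent to every $j\in W\setminus\{i\}$. So $Y\cap N[y]$ is covered by $S_i$ and the cells $N(y)\cap N(j)$ for these $j$, which gives $\kappa(Y\cap N[y])\le\omega+w\le2\omega$. By Claim~\ref{cl:bad}, this step costs at most $4t\gamma w\omega$ cells in total.

\medskip
Summing over the four steps and using $w\le2\gamma\omega$ and $t\ge2$, we obtain
\[
 \kappa(X_0)\le10t^2h^2w^2+(4t+2)\gamma w\omega\le\big(40t^2h^2+8t+4\big)\gamma^2\omega^2\le50t^2h^2\gamma^2\omega^2 .
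\]
This proves Lemma~\ref{lem:step}.\qed

\subsection{Proof of Theorem~\ref{thm:power}}
Let $\eps=\omega^{-1/(3^rC)}$ and $A=200t^216^r$. We must show that the vertices outside $K$ with at most $r$ neighbors in $K$ can be covered by $A\eps\omega^2$ cells. If $\eps>\frac1{4t}$, then $A\eps\ge1$ and this follows from Lemma~\ref{lem:wagon}. So assume that $\eps\le\frac1{4t}\le\frac18$. For $0\le j\le r$, put
\[
 h_j=4^{r-j}\qquad\text{and}\qquad\gamma_j=\eps^{3^{r-j}} .
\]
For $j\ge1$ we have $2h_j\le8^r\le\eps^{-3^{r-1}}$ and $1/\gamma_j\le\eps^{-3^{r-1}}$. Hence $2h_j/\gamma_j\le\eps^{-3^r}=\omega^{1/C}$, and Lemma~\ref{lem:step} is applicable with $h_j$ and $\gamma_j$.

\begin{claim}\label{cl:induction}
Let $0\le j\le r$. If $(X,B)$ is $h_j$-expanding and every vertex of $X$ has at most $j$ neighbors in $B$, then $\kappa(X)\le A\gamma_j\omega^2$.
\end{claim}
\begin{poc}
We use induction on $j$. Every vertex of $X$ has a neighbor in $B$, so $X$ is empty when $j=0$. Let $j\ge1$. Partition $B$ into at most $2/\gamma_j$ blocks of size at most $\lceil\gamma_j\omega\rceil$. The sets $X\cap N(W)$, where $W$ ranges over the blocks, cover $X$.

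Apply Lemma~\ref{lem:step} to each block $W$. For $\ell\in[t]$, the pair $(X_\ell,B\setminus W)$ is $h_{j-1}$-expanding, and every vertex of $X_\ell$ has at most $j-1$ neighbors in $B\setminus W$. Since $\gamma_{j-1}=\gamma_j^3$, the induction hypothesis gives
\[
 \kappa(X)\le\frac{2}{\gamma_j}\Big(50t^2h_j^2\gamma_j^2+tA\gamma_j^3\Big)\omega^2
 =\Big(100t^2h_j^2+2tA\gamma_j\Big)\gamma_j\omega^2\le A\gamma_j\omega^2 .
\]
The last inequality uses $h_j^2\le16^r$ and $\gamma_j\le\frac1{4t}$.
\end{poc}

Let $X$ be the set of vertices outside $K$ with at most $r$ neighbors in $K$. As noted in Section~\ref{sec:main}, $(X,K)$ is $1$-expanding. Since $h_r=1$ and $\gamma_r=\eps$, Claim~\ref{cl:induction} with $j=r$ completes the proof.\qed

\section{The fractional chromatic number}\label{sec:frac}
We use the theorem of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}: for $d\ge2$, a triangle-free graph with $n$ vertices and average degree at most $d$ has an independent set of size $\Omega(n\log d/d)$. Lemma~\ref{lem:helly} replaces the edge count for $C_4$-free graphs in the usual proof of the bound on $R(C_4,K_\omega)$.

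\begin{proof}[Proof of Theorem~\ref{thm:frac}]
As before, we work in the complement $H$. Let $s=1/\chi_f(G)$; we may assume that $s$ is smaller than a suitable absolute constant. By linear programming duality, there is a probability measure $\mu$ on $V(H)$ under which every clique has measure at most $s$. Apply Lemma~\ref{lem:helly} with $t=2$ to the normalized restriction of $\mu$ to a set $Y$. It shows that the complete pairs in $Y$ have $\mu$-measure at most $256\sqrt s\,\mu(Y)^{3/2}$.

Put $p=512\sqrt s$ and $X=\{v:\mu(N[v])\le p\}$. Taking $Y=V(H)$ and using Markov's inequality, we get $\mu(X)\ge1/2$. Draw $n$ vertices independently from $\mu$ conditioned on $X$. Form a graph on $[n]$ by joining two indices when the corresponding vertices are equal or adjacent. A given pair is an edge with probability at most $2p$. Taking $Y=N[v]$ for $v\in X$, we see that a given triple is a triangle with probability at most $4\cdot256\sqrt s\,p^{3/2}=O(s^{5/4})$.

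Let $n=\lfloor cs^{-5/8}\rfloor$ for a small absolute constant $c>0$, so that the expected number of triangles is at most $n/8$. With positive probability, there are at most $n/2$ triangles and at most $2pn^2$ edges. Deleting one vertex from each triangle leaves a triangle-free graph with at least $n/2$ vertices and average degree at most $d=8pn=\Theta(s^{-1/8})$. Its independent sets correspond to independent sets of $H$ of the same size. Therefore
\[
 \omega=\Omega\Big(\frac{n\log d}{d}\Big)=\Omega\Big(\sqrt{\chi_f(G)}\,\log\chi_f(G)\Big).
\]
As $\chi_f(G)\ge\omega$, the theorem follows.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{The size of the saving}
Each application of Lemma~\ref{lem:step} creates about $1/\gamma$ new instances, so the next application needs a parameter that is a higher power of $\gamma$. This limits Theorem~\ref{thm:power} to $r=O(\log\log\omega)$ and is the source of the double logarithm. If the exponent $1/(3^rC)$ could be replaced by $c/r$, the proof of Theorem~\ref{thm:main} would save a factor of order $\sqrt{\log\omega}$ for $t=2$.

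\subsection{Integral versus fractional piercing}
Theorem~\ref{thm:frac} suggests asking whether $f_2(\omega)=O(\omega^2/\log^2\omega)$. By~\eqref{eq:ramsey}, any stronger bound would also improve the estimate for $R(C_4,K_\omega)$ quoted in the introduction. A proof would need to control the gap between integral and fractional piercing in $\C B(G)$ when the chromatic number is close to $\omega^2$. Convexity alone does not keep such gaps small: Bhore, Browne and Zheng~\cite{BBZ} recently showed that they can be polynomially large for convex sets in $\mathbb R^3$.

\begin{thebibliography}{99}
\bibitem{ALXZ} J. Ai, H. Liu, Z. Xu and Q. Zhou, Piercing independent sets in graphs without large induced matching, arXiv:2403.19737.
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} 29 (1980), 354--360.
\bibitem{Alon} N. Alon, Piercing $d$-intervals, \emph{Discrete Comput. Geom.} 19 (1998), 333--334.
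\bibitem{AKMM} N. Alon, G. Kalai, J. Matou\v{s}ek and R. Meshulam, Transversal numbers for hypergraphs arising in geometry, \emph{Adv. in Appl. Math.} 29 (2002), 79--101.
\bibitem{AK} N. Alon and D. J. Kleitman, Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem, \emph{Adv. Math.} 96 (1992), 103--112.
\bibitem{BBZ} S. Bhore, R. Browne and D. W. Zheng, Strong lower bounds for weak epsilon-nets, arXiv:2610.40982.
\bibitem{BK} T. Bohman and P. Keevash, The early evolution of the $H$-free process, \emph{Invent. Math.} 181 (2010), 291--336.
\bibitem{CLRZ} Y. Caro, Y. Li, C. C. Rousseau and Y. Zhang, Asymptotic bounds for some bipartite graph: complete graph Ramsey numbers, \emph{Discrete Math.} 220 (2000), 51--56.
\bibitem{CG} F. Chung and R. Graham, \emph{Erd\H{o}s on Graphs: His Legacy of Unsolved Problems}, A K Peters, 1998.
\bibitem{GH} S. Gaspers and S. Huang, $(2P_2,K_4)$-free graphs are $4$-colorable, \emph{SIAM J. Discrete Math.} 33 (2019), 1095--1120.
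\bibitem{Geisser} M. Gei{\ss}er, \emph{Colourings of $P_5$-free graphs}, PhD thesis, TU Bergakademie Freiberg, 2022.
\bibitem{Gyarfas} A. Gy\'arf\'as, Problems from the world surrounding perfect graphs, \emph{Zastos. Mat.} 19 (1987), 413--441.
\bibitem{GHS} A. Gy\'arf\'as, A. Hubenko and J. Solymosi, Large cliques in $C_4$-free graphs, \emph{Combinatorica} 22 (2002), 269--274.
\bibitem{Holmsen} A. F. Holmsen, Large cliques in hypergraphs with forbidden substructures, \emph{Combinatorica} 40 (2020), 527--537.
\bibitem{HolmsenSurvey} A. F. Holmsen, Helly type problems in convexity spaces, arXiv:2408.05871.
\bibitem{LSSX} H. Liu, C. Shangguan, J. Skokan and Z. Xu, Beyond chromatic threshold via the $(p,q)$-theorem, and a sharp blow-up phenomenon, arXiv:2403.17910.
\bibitem{SS} A. Scott and P. Seymour, A survey of $\chi$-boundedness, \emph{J. Graph Theory} 95 (2020), 473--504.
\bibitem{Wagon} S. Wagon, A bound on the chromatic number of graphs without certain induced subgraphs, \emph{J. Combin. Theory Ser. B} 29 (1980), 345--346.
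\end{thebibliography}

\end{document}
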